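\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\d{\textup{d}}
\def\e{\epsilon}
\def\ii{\mathrm{i}}
\def\cc{\mathsf{C}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{\bf Non-uniqueness for Uniformly Elliptic Fokker--Planck Equations in the Plane and the Sharp Sobolev Condition on the Diffusion Coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}
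\maketitle

\begin{abstract}
We construct uniformly elliptic, time-dependent diffusion coefficients in dimension two for which the Fokker--Planck equation without drift has infinitely many bounded positive solutions with the same initial datum. Uniqueness in law for the associated stochastic differential equation fails from every starting point. This decides the case of the weak uniqueness problem that lies between the planar time-independent theorem of Krylov and the three-dimensional counterexample of Nadirashvili. For every $p<2$, the gradient of the coefficient can be taken in $L^p_tL^\infty_x$ or in $L^\infty_tL^p_x$. Consequently, in every dimension $d\geq2$, the condition $\nabla\sigma\in L^q_tL^p_x$ guarantees uniqueness of bounded solutions if and only if $p\geq2$ and $q\geq2$. The square integrability required in the DiPerna--Lions theory of degenerate diffusions is therefore sharp, and uniform ellipticity does not lower it.
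\end{abstract}

\section{Introduction}
Let $W$ be a Brownian motion in $\R^d$. The time marginals of a solution to the stochastic differential equation (SDE)
\begin{equation}\label{SDE}
\d X_t=b(t,X_t)\,\d t+\sigma(t,X_t)\,\d W_t
\end{equation}
satisfy the Fokker--Planck equation (FPE)
\begin{equation}\label{FPE}
\partial_t\rho+\dv(b\rho)=\sum_{i,j=1}^d\partial_{ij}(a_{ij}\rho),\qquad a:=\tfrac12\sigma\sigma^*.
\end{equation}
We ask how much regularity of $\sigma$ is needed for the initial law to determine the solution. The matrix $a$ is called \emph{uniformly elliptic} if $\Lambda^{-1}I\leq a\leq\Lambda I$ for some $\Lambda\geq1$.

There are two bodies of work on this question. The first concerns uniqueness in law from every starting point. For $b=0$, It\^o's argument applies when the Lipschitz constant of $\sigma(t,\cdot)$ is square integrable in time. For uniformly elliptic $a$, Stroock and Varadhan \cite{SV} showed that continuity is enough. Measurability is enough if $d=1$, or if $d=2$ and $a$ is independent of time; see Krylov \cite{Kr69} and \cite[Exercises 7.3.3 and 7.3.4]{SV}. Nadirashvili \cite{Na} proved that it is not enough if $d\geq3$; see also Safonov \cite{Sa}, and \cite{Kr04} for further positive results. This leaves time-dependent coefficients in the plane, a case which to our knowledge has remained undecided.

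The second body of work restricts attention to solutions with bounded densities, following DiPerna and Lions \cite{DL} and Ambrosio \cite{Am}. Figalli \cite{Fi} and Le Bris and Lions \cite{LL} brought this point of view to diffusions. It allows $a$ to degenerate, and was developed in \cite{RZ,Lu,Tr,CJ,Gr}, among other papers. Li and Luo \cite{LiLuo} proved quantitative stability estimates. Recently Li and Mu \cite{LiMu} extended them to drifts with partial fractional regularity, and to drifts whose gradient is a singular integral. The hypotheses on $b$ have thus been weakened repeatedly, and Depauw's example \cite{De} shows that little room is left. By contrast, the Sobolev hypothesis on a general diffusion coefficient has stayed at or above
\begin{equation}\label{L2}
\nabla\sigma\in L^2_tL^2_{x,\mathrm{loc}}.
\end{equation}
For instance, \cite{LiMu} assumes $\nabla\sigma\in L^2_tL^{2r}_x$ with $r>1$. In the probabilistic proofs the square arises when two solutions are driven by the same Brownian motion. Since \eqref{FPE} involves only laws, one may suspect that \eqref{L2} is an artifact of this coupling, at least when $a$ is uniformly elliptic.

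We answer both questions by means of two constructions. In each of them $d=2$, $b=0$, the matrix $a$ is uniformly elliptic, and $p<2$ is arbitrary.

First, Theorem \ref{thm1} gives non-uniqueness of bounded solutions for a matrix
\begin{equation}\label{shear}
a(t,x)=\diag\big(a_1(t,x_2),\,a_2(t,x_1)\big)
\end{equation}
with $\nabla a\in L^p_tL^\infty_x$. Such a matrix is divergence free, so the compressibility conditions of \cite{Fi,LL,LiMu} hold trivially. In particular, the Lipschitz dependence on time in Figalli's uniqueness theorem for elliptic coefficients \cite{Fi} cannot be dropped.

Second, Theorem \ref{thm2} gives non-uniqueness with $\nabla a\in L^\infty_tL^p_x$, among densities that stay as close to $1$ as we wish.

Together these results identify the exponents for which $\nabla\sigma\in L^q_tL^p_x$ implies uniqueness: they are exactly those allowed by \eqref{L2} (Corollary \ref{sharp}). Outside this range no stability estimate like those of \cite{LiLuo,LiMu} can hold, with any modulus. Each construction also makes the planar SDE non-unique in law from every starting point (Theorem \ref{thmSDE}). We do not decide whether time-independent examples of class $W^{1,p}$, $p<2$, exist when $d\geq3$.

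The mechanism is an amplification. Suppose that in a short time interval the equation can create an oscillation of frequency $\lambda^j$ in $x_1$ out of nothing. Use $k$ such intervals, with $j=1,\dots,k$. A diffusion in $x_2$ whose strength depends on $x_1$ then converts all $k$ oscillations into one oscillation of frequency $1$ in $x_2$. A bounded function can have $k$ lacunary Fourier coefficients of size $k^{-1/2}$, so the amplitude grows by a factor of order $\sqrt k$. After exchanging the coordinates, the whole process can serve as one of its own short intervals. Because of the gain, the amplitudes needed at small scales are summable.

Passing an ambiguity upwards through infinitely many scales is the idea behind \cite{Na,Sa}. Self-similar stages accumulating in time appear in \cite{De}. Miller \cite{Mi} used time-dependent coefficients to move solutions between Fourier modes, in order to disprove backward uniqueness. For \eqref{shear} the FPE reads $\partial_t\rho=\dv(a\nabla\rho)$, and our solutions are pathological in the sense of Serrin \cite{Se}: they lie outside the energy class.

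\textbf{Structure of the paper}\quad Section \ref{pre} contains definitions and standard tools. Section \ref{time} gives the first construction. It ends with a uniqueness result showing that the ellipticity constant there must depend on $p$. Section \ref{space} gives the second construction and the application to SDEs.

\textbf{Notation}\quad From now on $b=0$ and $\sigma=(2a)^{1/2}$. For uniformly elliptic $a$, the gradients of $a$ and $\sigma$ are pointwise comparable. The torus $\T^d=(\R/2\pi\Z)^d$ carries normalized Lebesgue measure, and functions on it are identified with periodic functions. We put $J(x_1,x_2):=(x_2,x_1)$ and $a:\nabla^2\varphi:=\sum a_{ij}\partial_{ij}\varphi$. The maximum norm on $\R^2$ is $|\cdot|_\infty$, and $|a|$ is the operator norm. The letters $C,c$ denote positive absolute constants.

\section{Preliminaries}\label{pre}

\begin{definition}[Bounded solutions and null solutions]
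A function $\rho\in L^\infty((0,T)\times\T^d)$ is a \emph{bounded solution} of \eqref{FPE} with initial datum $\rho_0$ if
\[
\int_{\T^d}\rho_0\,\varphi(0)\,\d x+\int_0^T\!\!\int_{\T^d}\rho\,(\partial_t\varphi+a:\nabla^2\varphi)\,\d x\,\d t=0
\]
for every smooth $\varphi$ with $\varphi(T)=0$. Measure-valued solutions are defined in the same way. A \emph{null solution} is a bounded solution $g\not\equiv0$ with initial datum $0$.
\end{definition}

We always use the representative that is weakly continuous in time. A null solution $g$ has mean zero at each time. Hence, if $m\geq1/2$ is a bounded solution with initial datum $1$, then for all small $\theta$ the functions $m+\theta g$ are distinct positive probability solutions with that datum. Null solutions will be obtained as follows.

\begin{lemma}\label{limit}
Let $a^n$ be uniformly bounded, with $a^n\to a$ almost everywhere. Let $g^n:[0,T]\times\T^d\to\R$ be uniformly bounded and measurable. Assume that for every smooth $\varphi$,
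\begin{equation}\label{defect}
\int g^n(T)\varphi(T)\,\d x-\int_0^T\!\!\int g^n(\partial_t\varphi+a^n:\nabla^2\varphi)\,\d x\,\d t\longrightarrow0,
\end{equation}
and that $\inf_n\int g^n(T)h\,\d x>0$ for some $h\in L^1(\T^d)$. Then \eqref{FPE} has a null solution.
\end{lemma}

\begin{proof}
Along a subsequence, $g^n\to g$ and $g^n(T)\to g_T\neq0$ weakly-$*$ in $L^\infty$. Since $a^n\to a$ in $L^1$, we get $\int g_T\varphi(T)=\iint g(\partial_t\varphi+a:\nabla^2\varphi)$ for every $\varphi$. Thus $g$ is a solution with initial datum $0$, and $g\not\equiv0$.
\end{proof}

\begin{theorem}[Superposition principle]\label{sp}
Let $a$ be bounded, measurable and periodic. Let $(\mu_t)$ be a weakly continuous curve of probability measures on $\T^d$ solving \eqref{FPE}, and let $\nu$ be a probability measure on $\R^d$ whose projection is $\mu_0$. Then \eqref{SDE} has a weak solution with initial law $\nu$ whose marginals project onto $\mu_t$.
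\end{theorem}

This is the periodic form of \cite[Theorem 2.5]{Tr}. One applies that theorem to the image of $(\mu_t)$ under the standard embedding $\T^d\subset\R^{2d}$, and lifts the resulting continuous paths to $\R^d$.

Our approximate coefficients on $[0,T]\times\R^2$ will be uniformly elliptic, and smooth with bounded derivatives on each of finitely many time intervals. For such coefficients the diffusion $X$ started at $(s,y)$ has a unique law $\PP_{s,y}$ and a transition density $\mathsf p(s,y;t,x)$. The unique bounded, or integrable, solution of \eqref{FPE} with datum $f$ at time $s$ is
\[
U_{s,t}f(x):=\int\mathsf p(s,y;t,x)f(y)\,\d y.
\]
If $\int_s^t\sup_{|x-y|_\infty\leq R}|a(r,x)|\,\d r\leq v$, the exponential martingale inequality gives
\begin{equation}\label{exit}
\PP_{s,y}\Big(\sup_{s\leq r\leq t}|X_r-y|_\infty\geq R\Big)\leq4e^{-R^2/(4v)}.
\end{equation}
In particular,
\begin{equation}\label{moment}
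\E_{s,y}\,e^{2|X_t-y|}\leq C\qquad\text{if }|a|\leq6\text{ and }t-s\leq6.
\end{equation}
Finally, Aronson's estimate \cite{Ar} states that
\begin{equation}\label{aronson}
\mathsf p(s,y;s+1,x)\leq M e^{-|x-y|^2/M},
\end{equation}
where $M$ depends only on $\Lambda$ and on the supremum of $|\nabla a|$ over $[s,s+1]\times\R^2$.

\section{Sharpness of the integrability in time}\label{time}
\subsection{Main result}

\begin{theorem}\label{thm1}
For every $p\in[1,2)$ there exist $T>0$ and a uniformly elliptic matrix $a$ of the form \eqref{shear} on $[0,T]\times\T^2$ with the following properties.
\begin{itemize}
\item[(1)] \textbf{(Regularity)} For each $t$ the function $a(t,\cdot)$ is smooth, and
\[
\int_0^T\|\nabla a(t)\|_{L^\infty}^p\,\d t<\infty.
\]
\item[(2)] \textbf{(Non-uniqueness)} The constant $1$ solves \eqref{FPE}, and there is a null solution.
\end{itemize}
\end{theorem}

\begin{remark}
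If ellipticity is given up, a change of time makes the regularity uniform. Put $\omega(t):=(1+\|\nabla a(t)\|_{L^\infty})^p$ and use $\int_0^t\omega$ as the new time. The new diffusion coefficient $\omega^{-1/2}\sigma$ is bounded in $C^{p/2}(\T^2)$. So for degenerate equations uniqueness fails with $\sigma\in L^\infty_tC^\alpha_x$, for any $\alpha<1$.
\end{remark}

\subsection{Proof of Theorem \ref{thm1}}
For a matrix of the form \eqref{shear}, the FPE is
\begin{equation}\label{nondiv}
\partial_tg=a_1\partial_{11}g+a_2\partial_{22}g.
\end{equation}
Hence $U_{s,t}1=1$, and $U_{s,t}$ is a contraction for the supremum norm $\|\cdot\|$ on complex functions on $\R^2$. We write $\mathbf e_\xi(x):=e^{\ii\xi\cdot x}$.

Fix $k:=2^{18}$. Let $\lambda\geq2k$ be an integer so large that
\begin{equation}\label{lambda}
k\lambda^{p-2}\leq\frac12,\qquad
\sup_{|\xi|\leq2}\ 2k\sum_{l\in\Z^2\setminus\{0\}}e^{-|\xi+\lambda l|^2}\leq\frac1k.
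\end{equation}
Using a classical Riesz product (see \cite{Zy}), define
\[
\Phi(s):=\frac14+\frac18\operatorname{Im}\prod_{j=1}^k\Big(1+\frac{\ii}{\sqrt k}\cos\lambda^js\Big),\qquad q:=-\log\Phi.
\]
The product has modulus at most $\sqrt e$, so $1/2\leq q\leq4$. The sums $\sum_j\iota_j\lambda^j$ with $\iota_j\in\{0,\pm1\}$ are all distinct. Expanding the product therefore gives
\begin{equation}\label{riesz}
\int_\T e^{\ii\lambda^js}\,\Phi(s)\,\d s=\frac1{16\sqrt k},\qquad1\leq j\leq k.
\end{equation}
Last, choose $\e\in(0,1/2)$ such that
\begin{equation}\label{eps}
\e\,\big\|\partial_{11}\big(\mathbf e_\zeta\,e^{-rq(x_1)}\big)\big\|\leq\frac1k\qquad\text{for }|\zeta|\leq2\lambda^k,\ 0\leq r\leq2.
\end{equation}

Let $T:=2/(1-\sum_{j=1}^k\lambda^{-2j})\leq3$. Put $t_0:=0$ and $t_j:=t_{j-1}+T\lambda^{-2j}$, so that $t_k=T-2$. Define $a^0:=I$ and
\[
a^{n+1}(t,x):=
\begin{cases}
J\,a^n\big(\lambda^{2j}(t-t_{j-1}),\lambda^jJx\big)\,J,&t_{j-1}\leq t<t_j,\ 1\leq j\leq k,\\
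\diag(\e,q(x_1)),&T-2\leq t<T-1,\\
I,&T-1\leq t\leq T.
\end{cases}
\]
Each $a^n$ has the form \eqref{shear}, is $2\pi/\lambda$-periodic in both variables, and satisfies $\e I\leq a^n\leq4I$. The next lemma is the amplification step. Functions with jumps in time are taken to be right continuous.

\begin{lemma}\label{bloch}
For every $n\geq0$ and every $\xi\in\R^2$ with $|\xi-(0,1)|\leq1/k$, there is a function $g=g^n_\xi:[0,T]\times\R^2\to\mathbb C$ such that:
\begin{itemize}
\item[(i)] $g(0)=0$, and $\mathbf e_{-\xi}\,g$ is $2\pi$-periodic in both variables;
\item[(ii)] $g$ solves \eqref{nondiv} with coefficient $a^n$, apart from at most $k^n$ jumps in time, each of the form $\kappa\mathbf e_\zeta$ with $|\kappa|\leq2^{-n}$ and $|\zeta|\geq\lambda^n/2$;
\item[(iii)] $\|g(T)-\mathbf e_\xi\|\leq1/k$, and $\|g(t)\|\leq2k$ for all $t$.
\end{itemize}
\end{lemma}

\begin{proof}
For $n=0$ take $g(t)=0$ for $t<T$, and $g(T)=\mathbf e_\xi$. Assume the lemma for $n$ and fix $\xi$. Put
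\[
\zeta^j:=\xi+(\lambda^j,0),\qquad\xi^j:=\lambda^{-j}J\zeta^j=(0,1)+\lambda^{-j}J\xi.
\]
Since $\lambda\geq2k$, the induction hypothesis applies to $\xi^j$. Let $G_j(t):=0$ for $t<t_{j-1}$, and
\[
G_j(t,x):=g^n_{\xi^j}\big(\lambda^{2j}(t-t_{j-1}),\lambda^jJx\big)\qquad\text{for }t_{j-1}\leq t\leq t_j.
\]
For $t>t_j$ let $G_j(t):=U_{t_j,t}G_j(t_j)$, where $U$ is the propagator for $a^{n+1}$. Then $\|G_j(t_j)-\mathbf e_{\zeta^j}\|\leq1/k$, and $\|G_j(t)\|\leq2$ for $t\geq t_j$. Up to time $t_j$ the function $\mathbf e_{-\xi}G_j$ is $2\pi/\lambda$-periodic. It remains so afterwards, because the coefficient has this period.

We follow $G_j$ through the three remaining stages. On $[t_j,T-2]$ it hardly changes. Indeed, $|\zeta^j|\leq2\lambda^j$ and $t_k-t_j\leq6\lambda^{-2j-2}$, so Duhamel's formula gives
\[
\|U_{t_j,T-2}\,\mathbf e_{\zeta^j}-\mathbf e_{\zeta^j}\|\leq4|\zeta^j|^2(t_k-t_j)\leq96\lambda^{-2}\leq1/k.
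\]

On $[T-2,T-1]$ the function $\mathbf e_{\zeta^j}\exp(-(t-T+2)\xi_2^2q(x_1))$ solves \eqref{nondiv} up to an error of at most $1/k$, by \eqref{eps}. Also $|e^{-\xi_2^2q}-\Phi|\leq4|\xi_2^2-1|\leq12/k$. Therefore
\[
\big\|G_j(T-1)-\mathbf e_\xi\,e^{\ii\lambda^jx_1}\Phi(x_1)\big\|\leq15/k.
\]
Let $G:=\sum_jG_j$ and write $G(T-1)=\mathbf e_\xi\sum_{l\in\Z^2}P_l\,\mathbf e_{\lambda l}$. Then $|P_l|\leq2k$, and \eqref{riesz} gives
\[
|P_0|\geq\frac{\sqrt k}{16}-15=17.
\]

On $[T-1,T]$ the equation is the heat equation. By \eqref{lambda},
\[
\|G(T)-\gamma\,\mathbf e_\xi\|\leq1/k,\qquad\text{where }\gamma:=e^{-|\xi|^2}P_0\text{ and }|\gamma|\geq17e^{-2}>2.
\]
Set $g^{n+1}_\xi:=G/\gamma$. Properties (i), (ii) and the first part of (iii) follow. At any time, one $G_j$ is bounded by $2k$ and the others by $2$. Thus $\|G(t)\|\leq4k$, which gives the second part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
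The matrices $a^l(t)$, $l\geq n$, coincide for $t$ outside $k^n$ intervals of total length $T(\sum_j\lambda^{-2j})^n$. Hence $a^n(t)$ is eventually constant in $n$ for almost every $t$. Call the limit $a(t)$, and put $a(t):=I$ at the remaining times. The numbers $N_n:=\int_0^T\|\nabla a^n(t)\|^p\,\d t$ satisfy
\[
N_{n+1}\leq\|q'\|^p+N_n\sum_{j=1}^k\lambda^{j(p-2)}\leq\|q'\|^p+\tfrac12N_n.
\]
So (1) follows from Fatou's lemma.

For (2), apply Lemma \ref{limit} to the periodic functions $g^n:=\operatorname{Re}g^n_{(0,1)}$, with $h=\cos x_2$. The expression in \eqref{defect} is the sum of the jumps tested against $\varphi$. By (ii) and one integration by parts, its modulus is at most $C(k/2\lambda)^n\|\nabla\varphi\|_{L^\infty}$, which tends to $0$. The other hypotheses follow from (iii).
\end{proof}

\subsection{Dependence on the ellipticity constant}
Part (2) of the next proposition shows that in Theorem \ref{thm1} the constant $\Lambda$ must tend to infinity as $p\uparrow2$. Part (1) is the known positive result under \eqref{L2}; compare \cite{RZ,Tr}. We include the standard duality proof, which covers both.

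\begin{proposition}\label{unique}
Let $\Lambda^{-1}I\leq a\leq\Lambda I$ on $[0,T]\times\T^d$. There is no null solution in either of the following cases:
\begin{itemize}
\item[(1)] $\nabla a\in L^p((0,T)\times\T^d)$ with $p=2$;
\item[(2)] $\dv a=0$ and $\nabla a\in L^p((0,T)\times\T^d)$, for a certain $p=p(d,\Lambda)<2$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $f$ be smooth. We claim that the problem
\[
\partial_tu+\dv(a\nabla u)-(\dv a)\cdot\nabla u=f,\qquad u(T)=0,
\]
has a solution with $\nabla u\in L^{p'}$, where $p'$ is the conjugate exponent. In case (1), first mollify $a$. The maximum principle gives $|u|\leq T\|f\|_{L^\infty}$. Testing the equation with $u$ gives
\[
\Lambda^{-1}\|\nabla u\|_{L^2}^2\leq\|u\|_{L^\infty}\big(\|f\|_{L^1}+\|\dv a\|_{L^2}\|\nabla u\|_{L^2}\big),
\]
and we may pass to a weak limit. In case (2), take the energy solution. By the parabolic Meyers estimate \cite{GS}, its gradient lies in $L^r$ for some $r=r(d,\Lambda)>2$, and we set $p:=r'$.

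Let a subscript $\delta$ denote mollification in $x$, and let $A_j$ be the columns of $a$. Then
\[
\partial_tu_\delta+a:\nabla^2u_\delta-f_\delta=\sum_j\big[A_j\cdot\nabla(\partial_ju)_\delta-(A_j\cdot\nabla\partial_ju)_\delta\big].
\]
Since $\nabla A_j\in L^p$ and $\partial_ju\in L^{p'}$, the right-hand side tends to $0$ in $L^1$ by the commutator lemma \cite[Lemma II.1]{DL}. Testing a bounded solution $g$ with zero datum against $u_\delta$ therefore gives $\iint gf=0$. Hence $g=0$.
\end{proof}

\section{Sharpness of the integrability in space}\label{space}
\subsection{Main result}

\begin{theorem}\label{thm2}
For every $p\in[1,2)$ and $\delta\in(0,1/2]$, there exist $T>0$ and a uniformly elliptic diagonal matrix $a$ on $[0,T]\times\T^2$ with the following properties.
\begin{itemize}
\item[(1)] \textbf{(Regularity)} For each $t$ the function $a(t,\cdot)$ is smooth, and
\[
\sup_{t\in[0,T]}\|\nabla a(t)\|_{L^p}<\infty.
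\]
\item[(2)] \textbf{(Non-uniqueness)} The FPE \eqref{FPE} has a solution $m$ with initial datum $1$ and $|m-1|\leq\delta$, and it has a null solution.
\end{itemize}
\end{theorem}

Both examples extend to $\T^d$, $d>2$, by adding an identity block to $a$, and to any $T$ by rescaling time. Combining them with Proposition \ref{unique}(1) gives the following classification.

\begin{corollary}\label{sharp}
Let $d\geq2$ and $p,q\in[1,\infty]$. The following are equivalent:
\begin{itemize}
\item[(i)] for every uniformly elliptic $a$ with $\nabla\sigma\in L^q(0,T;L^p(\T^d))$, bounded probability solutions of \eqref{FPE} are determined by their initial datum;
\item[(ii)] $p\geq2$ and $q\geq2$.
\end{itemize}
\end{corollary}

\subsection{Proof of Theorem \ref{thm2}}
In Section \ref{time}, each small scale was active on the whole torus at once. We now divide it into small squares and activate only a few of them at a time. This has two consequences. The cut-offs disturb the constant solution, so we must keep track of a density $m$. Fourier modes are also no longer available. We replace them by localized profiles, and we replace the Riesz product by a majority function.

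\medskip
\textbf{Step I: Parameters.} Let $L$ be a large odd integer and put $k:=L^6$. Let $\lambda\geq e^L$ be a multiple of $8Lk$ with $k\lambda^{p-2}\leq1/2$, and put $\tau:=\lambda^{-2k-2}$. For $r\in\R$ define
\[
h(r):=\sign\cos\frac{\pi r}2,\qquad h_i(r):=h(\lambda^ir),\qquad H:=\sign\sum_{i=1}^kh_i,\qquad H_\tau:=e^{\tau\partial^2}H.
\]
Choose a smooth periodic function $q$, and then $\e>0$, such that
\begin{equation}\label{param}
|q|\leq1,\qquad e^{\tau\partial^2}|q-H|\leq e^{-L},\qquad\e\,(1+\|q'\|_{L^\infty}^2)\leq\tau.
\end{equation}
The constants $C,c$ remain absolute. The letter $M$ denotes constants that may depend on all these parameters, but not on the index $n$ below.

Let $\Gamma_r$ be the centered Gaussian density on $\R^2$ with covariance $2\diag(1,r)$. Put
\[
\bar\Gamma:=\tfrac12(\Gamma_1+\Gamma_3),\qquad K:=\tfrac12(\Gamma_1-\Gamma_3),\qquad\|f\|_w:=\int_{\R^2}e^{|x|}|f(x)|\,\d x.
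\]
For every probability measure $\nu$ on $[0,1/2]^2$,
\begin{equation}\label{positive}
\int_{\R^2}(K*\nu)(x)\,h(x_2)\,\d x\geq\frac1{30}.
\end{equation}
Indeed, the first harmonic of $h$ contributes at least $\frac2\pi(e^{-\pi^2/4}-e^{-3\pi^2/4})\cos\frac\pi4>0.037$. The others contribute less than $10^{-9}$ in total.

\medskip
\textbf{Step II: The coefficients.} Let $Q:=(-2L,2L)^2$ and $P:=[-L,L]^2$. Fix $\chi\in C_c^\infty(Q;[0,1])$ with $\chi=1$ on $P$ and $|\nabla^2\chi|\leq CL^{-2}$. Define $T\in[5,6]$ and $s\in[3,5]$ by
\[
T=5+\frac{T}{64L^2},\qquad s=3+\tau+s\sum_{i=1}^k\lambda^{-2i}.
\]
For $1\leq i\leq k$ let $Z_i:=4L\lambda^{-i}\Z^2\cap[0,1/2)^2$. This set has $\lambda^{2i}/(64L^2)$ points. We call a pair $(i,z)$ with $z\in Z_i$ a \emph{child}. Its \emph{square} is $z+\lambda^{-i}Q\subset P$, and its cut-off is $\chi_{i,z}(x):=\chi(\lambda^iJ(x-z))$. For fixed $i$ these squares are disjoint.

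We define diagonal matrices $0\leq B^n\leq2I$ on $[0,T]\times Q$. Put $B^0:=(s/T)\chi I$. The matrix $B^{n+1}$ runs through the following stages, in this order.
\begin{itemize}
\item[(a)] For one unit of time it equals $\chi\diag(2,1+q(x_1))$.
\item[(b)] Next come the \emph{rounds} $i=1,\dots,k$. In round $i$, split $Z_i$ into groups of $k$ points. Give the groups consecutive time intervals of length $T\lambda^{-2i}$. On the interval of a group, starting at $t_0$ say, $B^{n+1}$ is the sum over its points $z$ of
\[
J\,B^n\big(\lambda^{2i}(t-t_0),\lambda^iJ(x-z)\big)\,J.
\]
The round ends with an interval of length $1/k$, on which
\[
B^{n+1}=ks\lambda^{-2i}\Big(\chi-\sum_{z\in Z_i}\chi_{i,z}\Big)I.
\]
\item[(c)] For one unit of time each, it equals $\tau\chi I$, then $\chi\diag(0,1-q(x_1))$, then $\chi I$.
\end{itemize}
The same groups and intervals are used for every $n$. The total duration is $T$, and the rounds end at $t_*:=T-3$. The \emph{box} of a child is the product of its time interval and its square. Define
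\[
m^n(t):=1+\int_0^t\big(\partial_{11}B^n_{11}+\partial_{22}B^n_{22}\big)\,\d r,\qquad a^n:=\frac{\e I+B^n}{m^n}.
\]

\begin{lemma}\label{coeff}
We have $\int_0^TB^n\,\d t=s\chi I$ and $|m^n-1|\leq CL^{-2}$. Moreover:
\begin{itemize}
\item[(i)] in the box of a child, $m^{n+1}$ and $a^{n+1}$ are the rescaled copies of $m^n$ and $a^n$;
\item[(ii)] outside these boxes, $m^{n+1}$ and $a^{n+1}$ do not depend on $n$, and $|\nabla a^{n+1}|\leq M$;
\item[(iii)] $m^{n+1}=1$ on $[t_*,T]\times P$;
\item[(iv)] from the end of the interval of a child $(i,z)$ to the end of round $i$, we have $m^{n+1}=1$ and $a^{n+1}=\e I$ on $z+\lambda^{-i}P$.
\end{itemize}
\end{lemma}

\begin{proof}
We argue by induction. A child contributes $s\lambda^{-2i}\chi_{i,z}I$ to $\int B^{n+1}\,\d t$, so a complete round contributes $s\lambda^{-2i}\chi I$. The first identity follows from the definition of $s$.

Outside $P$, the matrix $\int_0^tB^{n+1}$ has the form $\chi\diag(\alpha_1(t),\alpha_2(t,x_1))$ with $0\leq\alpha_j\leq s$. Only $\chi$ is differentiated in the definition of $m^{n+1}$, so $|m^{n+1}-1|\leq CL^{-2}$ there. For the same reason, stages (a) and (c) and the completed rounds contribute nothing to $m^{n+1}-1$ in $P$.

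During a round, $m^{n+1}-1$ therefore vanishes in $P$ outside the squares of that round. On the square of a child it vanishes before the child's interval, and equals the rescaled $m^n-1$ during that interval. Afterwards it is the rescaled function $m^n(T)-1=s\Delta\chi$, multiplied by a factor in $[0,1]$. All the assertions follow.
\end{proof}

Take $L$ so large that $|m^n-1|\leq\delta$. Then $\frac\e2I\leq a^n\leq6I$. Extend $a^n$ and $m^n$ to $\R^2$ with period $4L$. Since $a^nm^n=\e I+B^n$, the function $m^n$ solves the FPE with coefficient $a^n$.

At most $k$ children are active at any time. Hence $N_n:=\sup_t\int_Q|\nabla a^n(t)|^p\,\d x$ satisfies
\begin{equation}\label{sobolev}
N_{n+1}\leq M+k\lambda^{p-2}N_n\leq M+\tfrac12N_n.
\end{equation}

Now fix $n$. The periodic translates of $[0,T]\times Q$ are the \emph{cells} of generation $0$. For $l<n$, the boxes of the children of a cell of generation $l$ are cells of generation $l+1$. A cell of generation $l$ has \emph{its own coordinates}, obtained by translation, parabolic dilation and possibly $J$. In these it is $[0,T]\times Q$, and the coefficient inside it is $a^{n-l}$. Solutions are transformed as scalar functions. Two cells of the same generation whose time intervals overlap have the same interval, the same size and disjoint squares.

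\medskip
\textbf{Step III: Two estimates for the diffusion.} The first estimate says that the output of a child stays in place until $t_*$. The second describes the effect of stage (c).

\begin{lemma}\label{two}
In the coordinates of any cell of generation less than $n$, the following hold.
\begin{itemize}
\item[(1)] Let the interval of the child $(i,z)$ end at $t'$, and let $y\in S:=z+\frac12\lambda^{-i}P$. Then
\[
\PP_{t',y}\big(|X_{t_*}-y|>2kL\lambda^{-i-1}\big)\leq4ke^{-cL^2}.
\]
\item[(2)] For $|y|\leq1$,
\[
\big\|\mathsf p(t_*,y;T,\cdot)-\bar\Gamma(\cdot-y)-H_\tau(y_1)K(\cdot-y)\big\|_w\leq Ce^{-L}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(1) For the rest of round $i$, use Lemma \ref{coeff}(iv) and \eqref{exit} with $R=L\lambda^{-i-1}$ and $v=6\e\leq6\lambda^{-2i-2}$.

In a round $j>i$, apply \eqref{exit} at the starting point of the round, with $R=L\lambda^{-j}$. A square of side $2R$ inside $P$ meets at most four of the squares of that round. Each of them is active for a time $T\lambda^{-2j}$. The last interval of the round and the term $\e I$ contribute at most $C\lambda^{-2j}$. So we may take $v=C\lambda^{-2j}$. Summing over at most $k$ rounds proves (1).

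(2) Let $Y$ be the diffusion started at $(t_*,y)$ for the coefficient obtained by replacing $\chi$ and $m$ by $1$ on all of $\R^2$. By Lemma \ref{coeff}(iii), it can be coupled with $X$ so that the two agree until they leave $P$. By \eqref{exit}, \eqref{moment} and the Cauchy--Schwarz inequality, the laws of $X_T$ and $Y_T$ differ by at most $Ce^{-cL^2}$ in $\|\cdot\|_w$.

On $[T-2,T-1]$ we can write $Y^1_t=\eta+\sqrt{2\e}\,W'_{t-t_*}$. Here $\eta$ is Gaussian with mean $y_1$ and variance $2\tau$, and $W'$ is a Brownian motion. Given $Y^1$ up to time $T-1$, the vector $Y_T$ is Gaussian with mean $(Y^1_{T-1},y_2)$ and covariance $2\diag(1+\e,\gamma)$, where
\[
\gamma=2+\tau+3\e-\int_{T-2}^{T-1}q(Y^1_t)\,\d t\in[1,4].
\]
By \eqref{param}, $\E|\gamma-2+H(\eta)|\leq Ce^{-L}$. Also $Y^1_{T-1}-y_1$ is a centered Gaussian variable of variance at most $Ce^{-2L}$.

These Gaussian densities are Lipschitz in $\|\cdot\|_w$ with respect to their parameters, with constant $Ce^{|\text{mean}|}$. We first move the mean to $y$ and then change the covariance. This shows that the law of $Y_T$ is within $Ce^{-L}$ of $\E\,\Gamma_{2-H(\eta)}(\cdot-y)$. It remains to note that $\Gamma_{2-H}=\bar\Gamma+HK$ when $H=\pm1$, and that $\E H(\eta)=H_\tau(y_1)$.
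\end{proof}

\textbf{Step IV: Amplification.} For a cell $\cc$ of generation $n$, define $g_\cc$ in its own coordinates to be $0$ before time $T$, and $U_{T,t}K$ for $t\geq T$.

\begin{lemma}\label{amplify}
Let $L$ be large. For every cell $\cc$ of generation less than $n$, one can choose $g_\cc$ as a linear combination of the functions attached to its children, with coefficients in $[-1/2,1/2]$. The choice can be made so that every cell satisfies, in its own coordinates,
\begin{equation}\label{output}
\int g_\cc(T)\,\d x=0,\qquad\|g_\cc(T)-K*\nu_\cc\|_w\leq L^{-4},
\end{equation}
for some probability measure $\nu_\cc$ on $[0,1/2]^2$.
\end{lemma}

\begin{proof}
In generation $n$, \eqref{output} holds with $\nu_\cc$ the Dirac mass at $0$. Assume it for the children of $\cc$, and use the coordinates of $\cc$. Fix a child $\cc'=(i,z)$ whose interval ends at $t'$. Put
\[
f(x):=(K*\nu_{\cc'})(\lambda^iJ(x-z)),\qquad G:=g_{\cc'}(t_*),\qquad\beta_{\cc'}:=\int G(x)H_\tau(x_1)\,\d x.
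\]
Then $\int G=0$, and
\begin{equation}\label{child}
\|g_{\cc'}(t')-f\|_{L^1}\leq L^{-4}\lambda^{-2i},\qquad\int|g_{\cc'}(t')|\,e^{\lambda^i|x-z|}\,\d x\leq C\lambda^{-2i}.
\end{equation}
In this proof a quantity is called \emph{negligible} if its modulus is at most $Ce^{-L/5}\lambda^{-2i}$. We shall use the identity
\begin{equation}\label{count}
\sum_{\text{children}}\lambda^{-2i}=\frac k{64L^2}=\frac{L^4}{64}.
\end{equation}

\emph{The child acts on $\cc$ only through $\beta_{\cc'}$.} Write $G=G_1+G_2$. Here $G_1$ is the contribution of the paths that start in $S$ at time $t'$ and move by at most $2kL\lambda^{-i-1}$. Then $G_1$ is supported in $\{|x-z|\leq L\lambda^{-i}\}$, and $\|G_1\|_{L^1}\leq C\lambda^{-2i}$.

Outside $S$ we have $e^{|x|}\leq Ce^{-L/4}e^{\lambda^i|x-z|}$. So \eqref{child}, \eqref{moment}, Lemma \ref{two}(1) and the Cauchy--Schwarz inequality show that $\|G_2\|_w$ is negligible. Hence so are $\int G_1$ and $\|U_{t_*,T}G_2\|_w$.

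Apply Lemma \ref{two}(2) to $G_1$, and replace the center $y$ of $\bar\Gamma$ and $K$ by $z$. This replacement costs at most $CL/\lambda$ per unit mass. We obtain that
\begin{equation}\label{rankone}
\|g_{\cc'}(T)-\beta_{\cc'}K(\cdot-z)\|_w\quad\text{is negligible.}
\end{equation}

\emph{The profile $f$ survives until $t_*$.} Multiplying $f$ by a cut-off gives a function $f_0$ supported in $S$, with $|f_0|\leq C$, $|\nabla f_0|\leq C\lambda^i$ and $\|f-f_0\|_{L^1}$ negligible. Let $\phi$ be the positive or the negative part of $f_0$, and write $m$ for $m^n$ in the present coordinates. We have $U_{t',t_*}m(t')=m(t_*)$, and both $m(t')$ and $m(t_*)$ equal $1$ on $S$. Therefore
\[
(U_{t',t_*}\phi-\phi)(x)=\int\mathsf p(t',y;t_*,x)\,m(t',y)\big(\phi(y)-\phi(x)\big)\,\d y.
\]
This function has integral zero, so its $L^1$ norm is twice that of its positive part. By Lemma \ref{two}(1),
\[
\|U_{t',t_*}\phi-\phi\|_{L^1}\leq2\int_S\E_{t',y}\big(\phi(y)-\phi(X_{t_*})\big)^+\d y
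\leq CL^2\lambda^{-2i}\Big(\frac{kL}\lambda+ke^{-cL^2}\Big),
\]
which is negligible. So is $\|e^{\tau\partial_{11}}f-f\|_{L^1}\leq C\tau$. Together with \eqref{child}, this yields
\begin{equation}\label{beta}
\Big|\beta_{\cc'}-\int f(x)H(x_1)\,\d x\Big|\leq CL^{-4}\lambda^{-2i}.
\end{equation}

\emph{The gain.} Since $4$ divides $\lambda$, the functions $h_1,\dots,h_k$ are independent symmetric signs on $[0,1/2)$ with the uniform measure. Let $H^{(i)}$ be the conditional expectation of $H$ given $h_1,\dots,h_i$, extended periodically. Then
\[
H^{(i)}=H^{(i-1)}+d_ih_i,
\]
where $d_i\in[0,1]$ is a function of $h_1,\dots,h_{i-1}$. The mean of $d_i$ is the probability that the $k-1$ signs other than $h_i$ sum to zero. It equals
\[
2^{1-k}\binom{k-1}{(k-1)/2}\geq\frac1{2\sqrt k}.
\]

The function $H-H^{(i)}$ has mean zero on each interval $4\lambda^{-i-1}[l,l+1]$, $l\in\Z$. Thus $|\int f\,(H-H^{(i)})|\leq C\lambda^{-i-1}\|\nabla f\|_{L^1}$, which is negligible.

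Suppose that $z_1\notin\lambda^{1-i}\Z$. Then $H^{(i-1)}$ and $d_i$ are constant on $\{|x_1-z_1|<4L\lambda^{-i}\}$, and the mass of $|f|$ outside this strip is negligible. We also have $\int f=0$ and $\lambda^iz_1\in4\Z$. So \eqref{positive} and \eqref{beta} give
\[
\beta_{\cc'}\geq\lambda^{-2i}\Big(\frac{d_i(z_1)}{30}-CL^{-4}\Big).
\]
At least half of the points of $Z_i$ satisfy $z_1\notin\lambda^{1-i}\Z$. The average of $d_i(z_1)$ over these points is the mean of $d_i$. Indeed, $d_1$ is constant, and for $i\geq2$ their first coordinates are equally distributed among the intervals $\lambda^{1-i}(l,l+1)\subset[0,1/2)$. Using \eqref{count}, we conclude that for large $L$,
\[
\Sigma:=\sum_{\cc'}|\beta_{\cc'}|\geq\frac{k}{128L^2}\cdot\frac1{60\sqrt k}-C=\frac L{7680}-C\geq2.
\]

Put $g_\cc:=\Sigma^{-1}\sum_{\cc'}\sign(\beta_{\cc'})\,g_{\cc'}$. Let $\nu_\cc$ give mass $|\beta_{\cc'}|/\Sigma$ to the center of each child $\cc'$. By \eqref{rankone} and \eqref{count},
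\[
\|g_\cc(T)-K*\nu_\cc\|_w\leq CL^4e^{-L/5}\leq L^{-4}.\qedhere
\]
\end{proof}

\textbf{Step V: A uniform bound.} We claim that every cell satisfies, in its own coordinates,
\begin{equation}\label{pointwise}
|g_\cc(T,x)|\leq Me^{-|x|}.
\end{equation}
This is clear in generation $n$. For any other cell, \eqref{child}, \eqref{count} and \eqref{moment} give $\|g_\cc(T-1)\|_w\leq CL^4$. Almost every point of $[T-1,T]\times\R^2$ lies in a cell at least as large as $\cc$, and outside the boxes of the children of that cell. By Lemma \ref{coeff}(ii), the gradient of the coefficient is thus bounded by $M$ on this strip. Now \eqref{aronson} proves \eqref{pointwise}.

Consider all the cells of one generation that share a given time interval. In the coordinates of any one of them, their centers are $4L$-separated. By \eqref{pointwise}, the sum of their functions $|g_\cc|$ is at most $M$ at the end of that interval. Comparison with the solution $m^n$ shows that the sum stays below $3M$ at all later times.

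Choose the functions $g_\cc$ periodically, and let $g^n$ be their sum over the cells of generation $0$. Fix $t<T$. We expand $g^n(t)$ by Lemma \ref{amplify}, stopping at each cell that has ended by time $t$. This writes $g^n(t)$ as a combination of the $g_\cc(t)$ for which $\cc$ has ended but its parent has not. In generation $l$ the coefficients have modulus at most $2^{-l}$. The cells involved occupy at most $M$ time intervals, because their parents share one interval. Hence
\[
|g^n(t,x)|\leq M\sum_{l\geq0}2^{-l}\qquad\text{on }[0,T]\times\R^2,
\]
uniformly in $n$.

\medskip
\textbf{Step VI: Passage to the limit.} The time intervals of generation $l$ have total length $T(64L^2)^{-l}$. By Lemma \ref{coeff}, the functions $a^n(t)$ and $m^n(t)$ are therefore eventually constant in $n$ for almost every $t$. Call the limits $a(t)$ and $m(t)$, and put $a(t):=I$ at the remaining times. Then (1) follows from \eqref{sobolev}. The function $m$ solves \eqref{FPE} with initial datum $1$, and $|m-1|\leq\delta$.

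It remains to check the hypotheses of Lemma \ref{limit} on the torus $(\R/4L\Z)^2$. By \eqref{positive} and \eqref{output},
\[
\int_Qg^n(T,x)\,h(x_2)\,\d x\geq\frac1{30}-L^{-4}>0.
\]
The function $g^n$ starts from $0$ and solves the equation with coefficient $a^n$, except for jumps at the ends of the cells of generation $n$. Such a cell, of scale $r$, produces a copy of $K$ dilated by $r$, with a coefficient of modulus at most $2^{-n}$. Since $K$ is even and has integral zero, this jump contributes at most $C2^{-n}r^4\|\nabla^2\varphi\|_{L^\infty}$ to \eqref{defect}. The cells of generation $n$ in $[0,T]\times Q$ are disjoint, so $\sum r^4\leq1$. This proves \eqref{defect}, and there is a null solution. A parabolic dilation changes the period to $2\pi$, which completes the proof of Theorem \ref{thm2}.\qed

\subsection{An application to stochastic differential equations}

\begin{theorem}\label{thmSDE}
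Let $d\geq2$ and $p\in[1,2)$. In each of the classes
\[
\nabla\sigma\in L^p_tL^\infty_x\qquad\text{and}\qquad\nabla\sigma\in L^\infty_tL^p_{x,\mathrm{loc}}
\]
there is a periodic diagonal matrix $\sigma$, defined on a bounded time interval and with $\sigma\sigma^*$ uniformly elliptic, for which the following holds. For every initial law $\nu$ on $\R^d$, in particular for every Dirac mass, the equation
\[
\d X_t=\sigma(t,X_t)\,\d W_t
\]
has uncountably many weak solutions with different time marginals. If $\nu$ has a bounded density with compact support, these solutions have densities in $L^\infty_t(L^1\cap L^\infty)(\R^d)$.
\end{theorem}

\begin{proof}
Take $a$, a null solution $g$, and the solution $m$ from Theorem \ref{thm1} (where $m=1$) or from Theorem \ref{thm2}. Put $a:=I$ on $[-1,0)$ and start the equation at time $-1$. The heat flow carries the projection of $\nu$ to a smooth density $f\geq\kappa>0$ on $\T^d$ at time $0$.

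By Theorem \ref{sp}, there is a weak solution on $[0,T]$ whose marginals project onto $m$. Weighting its law by $f(X_0)$ gives another weak solution. Its projected marginals form a solution $\rho$ of \eqref{FPE} with $\rho(0)=f$ and $\kappa m\leq\rho\leq\|f\|_{L^\infty}m$.

For every small $\theta$, the heat flow on $[-1,0]$ followed by $\rho+\theta g$ on $[0,T]$ is therefore a probability solution of \eqref{FPE}. These solutions are distinct, and Theorem \ref{sp} turns each into a weak solution of the SDE with initial law $\nu$. Finally, a measure on $\R^d$ whose projection has a bounded density has a bounded density itself. This gives the last assertion.
\end{proof}

By the Yamada--Watanabe theorem, pathwise uniqueness fails for these equations as well.

\begin{thebibliography}{99}
\bibitem{Am} L. Ambrosio, Transport equation and Cauchy problem for BV vector fields, Invent. Math. 158 (2004), 227--260.
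\bibitem{Ar} D. G. Aronson, Non-negative solutions of linear parabolic equations, Ann. Scuola Norm. Sup. Pisa (3) 22 (1968), 607--694.
\bibitem{CJ} N. Champagnat, P.-E. Jabin, Strong solutions to stochastic differential equations with rough coefficients, Ann. Probab. 46 (2018), 1498--1541.
\bibitem{De} N. Depauw, Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan, C. R. Math. Acad. Sci. Paris 337 (2003), 249--252.
\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.
\bibitem{Fi} A. Figalli, Existence and uniqueness of martingale solutions for SDEs with rough or degenerate coefficients, J. Funct. Anal. 254 (2008), 109--153.
\bibitem{GS} M. Giaquinta, M. Struwe, On the partial regularity of weak solutions of nonlinear parabolic systems, Math. Z. 179 (1982), 437--451.
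\bibitem{Gr} S. Grube, Strong solutions to degenerate SDEs and uniqueness for degenerate Fokker--Planck equations, arXiv:2409.17135.
\bibitem{Kr69} N. V. Krylov, On It\^o's stochastic integral equations, Theory Probab. Appl. 14 (1969), 330--336.
\bibitem{Kr04} N. V. Krylov, On weak uniqueness for some diffusions with discontinuous coefficients, Stochastic Process. Appl. 113 (2004), 37--64.
\bibitem{LL} C. Le Bris, P.-L. Lions, Existence and uniqueness of solutions to Fokker--Planck type equations with irregular coefficients, Comm. Partial Differential Equations 33 (2008), 1272--1317.
\bibitem{LiLuo} H. Li, D. Luo, Quantitative stability estimates for Fokker--Planck equations, J. Math. Pures Appl. (9) 122 (2019), 125--163.
\bibitem{LiMu} H. Li, L. Mu, Well-posedness and quantitative stability for degenerate Fokker--Planck equations with rough coefficients, arXiv preprint, November 2026.
\bibitem{Lu} D. Luo, Fokker--Planck type equations with Sobolev diffusion coefficients and BV drift coefficients, Acta Math. Sin. (Engl. Ser.) 29 (2013), 303--314.
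\bibitem{Mi} K. Miller, Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients, Arch. Rational Mech. Anal. 54 (1974), 105--117.
\bibitem{Na} N. Nadirashvili, Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 24 (1997), 537--549.
\bibitem{RZ} M. R\"ockner, X. Zhang, Weak uniqueness of Fokker--Planck equations with degenerate and bounded coefficients, C. R. Math. Acad. Sci. Paris 348 (2010), 435--438.
\bibitem{Sa} M. V. Safonov, Nonuniqueness for second-order elliptic equations with measurable coefficients, SIAM J. Math. Anal. 30 (1999), 879--895.
\bibitem{Se} J. Serrin, Pathological solutions of elliptic differential equations, Ann. Scuola Norm. Sup. Pisa (3) 18 (1964), 385--387.
\bibitem{SV} D. W. Stroock, S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, Berlin, 1979.
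\bibitem{Tr} D. Trevisan, Well-posedness of multidimensional diffusion processes with weakly differentiable coefficients, Electron. J. Probab. 21 (2016), no. 22, 41 pp.
\bibitem{Zy} A. Zygmund, \emph{Trigonometric Series}, 2nd ed., Cambridge University Press, Cambridge, 1959.
\end{thebibliography}
\end{document}
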